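\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb}
\usepackage[breaklinks]{hyperref}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cl}{cl}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{Ultrametric skeletons with optimal dilation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $\e\in(0,1)$, every compact metric probability space $(X,d,\mu)$ has a compact subset of ultrametric distortion $O(1/\e)$ carrying a probability measure $\nu$ such that $\nu(B(x,r))\le \mu(B(x,(1+\e)r))^{1-\e}$ for all balls. The best previous dilation of the radius was $O(1/\e)$, and $1+\Theta(\e)$ is optimal. As $\e\to0$ the distortion can be taken to be $(2e+o(1))/\e$, with dilation arbitrarily close to $1$, and we prove that it can never be less than $2/\e$. We also show that the nonlinear Dvoretzky theorem fails at the critical distortion $2$: there are $n$-point metric spaces in which every subset that embeds into Hilbert space with distortion $2$ has size $n^{o(1)}$.
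\end{abstract}

\maketitle

\section{Introduction}

We prove the following sharp form of the ultrametric skeleton theorem.

\begin{theorem}\label{thm:main}
Fix $\e\in(0,1)$, a compact metric space $(X,d)$ and a Borel probability measure $\mu$ on $X$. There exist a compact set $S\subseteq X$ and a Borel probability measure $\nu$ supported on $S$ such that
\begin{enumerate}
\item $S$ has ultrametric distortion at most $124/\e$.
\item For all $x\in X$ and $r\in[0,\infty)$,
\begin{equation}\label{eq:main}
\nu(B(x,r))\le \mu\big(B(x,(1+\e)r)\big)^{1-\e}.
\end{equation}
\end{enumerate}
\end{theorem}

Here $B(x,r)$ is the closed ball, and $S$ has \emph{ultrametric distortion} at most $D$ if there is an ultrametric $\rho$ on $S$ with $d\le\rho\le Dd$. Equivalently,
\begin{equation}\label{eq:chain}
d(x_0,x_k)\le D\max_{1\le j\le k}d(x_{j-1},x_j)\qquad\text{for all }k\in\N\text{ and }x_0,\ldots,x_k\in S.
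\end{equation}
(Given~\eqref{eq:chain}, let $\rho(x,y)$ be the infimum of its right hand side over all chains from $x$ to $y$.) If $\nu(B(x,r))\le\mu(B(x,Cr))^\theta$ for all balls, we say that $(S,\nu)$ is a skeleton with \emph{exponent} $\theta$ and \emph{dilation} $C$.

Mendel and Naor~\cite{MN-skel}, building on~\cite{MN-haus}, obtained skeletons with distortion $O(1/\e)$, exponent $1-\e$ and dilation $C_\e=e^{O(1/\e^2)}$. In~\cite{MN-haus} they asked for the asymptotic behavior of the best dilation, in the formulation of the theorem in terms of covers by balls. Mendel conjectured in~\cite{Men21} that $C_\e=O(1/\e)$ and recently proved this in~\cite{Men26}, with distortion $16t$, exponent $1-1/t$ and dilation $33t$ for integers $t\ge2$. Theorem~\ref{thm:main} shows that the dilation need not grow at all. Conversely, Remark~\ref{rem:circle} shows that distortion $D$ forces dilation at least $1+1/(2D)$. Thus, at distortion of order $1/\e$, the best dilation is
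$$C_\e=1+\Theta(\e).$$
The same answer holds for covers: \eqref{eq:main} gives $\sum_i\mu(B(x_i,(1+\e)r_i))^{1-\e}\ge1$ whenever countably many balls $B(x_i,r_i)$ cover $S$, and Remark~\ref{rem:circle} uses only covers by one ball.

In fact we control $\nu$ on all sets, and with a better constant in the distortion. For $A\subseteq X$ and $s\ge0$ write $A^{+s}=\{x\in X:\ d(x,A)\le s\}$. Call $(D,\e,\eta)$ \emph{admissible} if every compact metric probability space $(X,d,\mu)$ has a compact subset $S$ of ultrametric distortion at most $D$, carrying a Borel probability measure $\nu$ such that
\begin{equation}\label{eq:sets}
\nu(A)\le\mu\left(A^{+\eta\diam(A)}\right)^{1-\e}\qquad\text{for every nonempty Borel set }A\subseteq X.
\end{equation}
Applied to balls, \eqref{eq:sets} gives dilation $1+2\eta$.

\begin{theorem}\label{thm:sets}
The following triples are admissible.
\begin{enumerate}
\item $\left(D,\frac{8}{D-8},\frac{32}{D-60}\right)$ for every $D>60$.
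\item $\left(D,\frac aD,\frac{C_a}{D}\right)$ for every $a>2e$ and $D\ge C_a$, where $C_a$ depends only on $a$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} is the case $D=124/\e$ of the first assertion. The second assertion lowers the distortion $9/\e$ of~\cite{MN-haus} to $(2e+o(1))/\e$. The constant $2e$ is the best one known even for the problem of finding large ultrametric subsets of finite spaces~\cite{NT}.

As in the earlier proofs, we repeatedly split a cluster into separated smaller clusters and discard what lies between them. In~\cite{MN-skel,Men26} the mass of a cluster is redistributed among its descendants, and a ball is then compared with a cluster that contains its intersection with $S$. This costs a dilation of the order of the distortion. We show instead that the splitting can be chosen to satisfy Hall's condition, so that discarded mass only has to travel the width of a gap. The measure $\nu$ is then controlled on sets much smaller than the clusters.

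\subsection{Nonlinear Dvoretzky theorems}
Let $\theta^*(D)$ be the supremum of those $\theta\ge0$ for which every sufficiently large $n$-point metric space has a subset of size at least $n^\theta$ and ultrametric distortion at most $D$. Let $R(n,D)$ be the largest integer such that every $n$-point metric space has a subset of that size which embeds into Hilbert space with distortion $D$. The study of $R(n,D)$ began in~\cite{BFM}. Bartal, Linial, Mendel and Naor~\cite{BLMN} proved that it is logarithmic in $n$ for $1<D<2$ and grows like a power of $n$ for $D>2$, and the case $D=2$ was left open. The best lower bounds, due to Naor and Tao~\cite{NT}, give
\begin{equation}\label{eq:NT}
\theta^*(D)\ge1-\frac{2e}{D}\qquad\text{and}\qquad\theta^*(2+\delta)\ge(1-o(1))\frac{\delta}{2\log(1/\delta)}\quad\text{as }\delta\to0^+.
\end{equation}
Naor and Tao asked whether $\theta^*(2+\delta)$ must tend to $0$ with $\delta$. Our next theorem shows that it does, even if Hilbert space is allowed as the target.

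\begin{theorem}\label{thm:lower}
Fix $K\in\N$. For all sufficiently large $N$ there is a metric space $X$ with $N^K$ points, all of whose nonzero distances lie in $[1,2K]$, such that for every $S\subseteq X$:
\begin{enumerate}
\item If $D\ge2$ and $S$ has ultrametric distortion at most $D$, then
$$|S|\le N^{K+1-\lceil 2K/D\rceil}(\log N)^{O_K(1)}.$$
\item If $S$ embeds into Hilbert space with distortion $2+4^{-K}K^{-2}$, then $|S|\le N(\log N)^{O_K(1)}$.
\end{enumerate}
\end{theorem}

Passing to $n$-point subspaces with $N=\lceil n^{1/K}\rceil$, and taking $K$ large, we obtain:

\begin{corollary}\label{cor:finite}
We have $\theta^*(D)\le1-2/D$ for every $D\ge2$, and $R(n,2)=n^{o(1)}$. Moreover, for $\delta\in(0,1/2)$ and $n$ large in terms of $\delta$ we have $R(n,2+\delta)\le n^{O(1/\log(1/\delta))}$.
\end{corollary}

A skeleton with exponent $\theta$ for the uniform measure on $n$ points has at least $n^\theta$ points, as one sees by taking $r=0$. So, whatever the dilation, the distortion in Theorem~\ref{thm:main} cannot be less than $2/\e$. Skeletons with a positive exponent exist at every distortion $D>2$, by the $2+\delta$ covering theorem of~\cite{MN-haus} and the argument of~\cite{MN-skel}. Corollary~\ref{cor:finite} shows that this is the exact range. We also settle the case of distortion $2$ in Tao's problem on Hausdorff dimension, which was left open in~\cite{MN-haus}.

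\begin{corollary}\label{cor:hausdorff}
For every $\alpha\in(0,\infty)$ there is a compact metric space of Hausdorff dimension $\alpha$ in which every subset that embeds into Hilbert space with distortion $2$ has Hausdorff dimension $0$.
\end{corollary}

We do not determine $\theta^*(D)$ exactly. Between~\eqref{eq:NT} and Corollary~\ref{cor:finite} there remains a factor $e$ in $1-\theta^*(D)$ as $D\to\infty$, and a logarithmic factor in $\theta^*(D)$ as $D\to2$. We do not know whether the dilation can stay bounded as $D\to2$. Finally, \cite{Men26} also constructs skeletons, with dilation $O(1/\e)$, that obey a lower bound on the $\nu$-measure of balls. We do not address such bounds here.

\section{Proof of Theorem~\ref{thm:sets}}

The following proposition reduces the problem to an inequality for a function of one variable. Its hypothesis is a one-step version of the admissibility condition for random radii in~\cite{NT}.

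\begin{proposition}\label{prop:W}
Let $\sigma,c>0$, $\e\in(0,1)$ and $0<\gamma_0\le\gamma_1<1$, and let $\gamma$ be a random variable with values in $[\gamma_0,\gamma_1]$. Suppose that $W:(0,\infty)\to(-\infty,\e]$ is bounded and Borel, vanishes on $(0,c]$, and satisfies
\begin{equation}\label{eq:W}
W(t)+\Pr[\gamma<t\le\gamma+\sigma]\le\E\left[W(t/\gamma)\right]\qquad\text{for all }t>0.
\end{equation}
If $b=\sigma/(c\gamma_0(1-\gamma_1))$ is less than $1/2$, then $\left(\frac2\sigma,\e,\frac{b}{1-2b}\right)$ is admissible.
\end{proposition}

We first deduce Theorem~\ref{thm:sets}, and then prove the proposition.

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
Set $\sigma=2/D$. For the first assertion let $\gamma$ be uniform on $[1/4,1/2-\sigma]$, and take
$$c=\frac12,\qquad \e=\frac{\sigma}{1/4-\sigma}=\frac8{D-8},\qquad W=\e\mathbf 1_{(1/2,\infty)}.$$
The probability in~\eqref{eq:W} is at most $\e$, and it vanishes unless $t\in(1/4,1/2]$. For such $t$ we have $W(t)=0$ and $W(t/\gamma)=\e$. For all other $t$ we use $W(t)\le W(t/\gamma)$. So~\eqref{eq:W} holds. Here $b=32/(D+4)<1/2$ and $b/(1-2b)=32/(D-60)$.

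For the second assertion fix $h\in(0,1/10)$ so small that
$$\frac1h\log\left(\frac{1/e+h^2}{1/e-h}\right)<\frac a2.$$
This is possible because the left hand side tends to $e$ as $h\to0$. Let $\gamma$ be uniform on $[\gamma_0,\gamma_1]=[1/e-h,1/e]$, and put $g=h^{-1}\mathbf 1_{(\gamma_0,\gamma_1+h^2]}$. If $\sigma\le h^2$ then $\Pr[\gamma<t\le\gamma+\sigma]\le\sigma g(t)$. Let $\Gamma_n$ be the product of $n$ independent copies of $\gamma$, with $\Gamma_0=1$, and define
$$u(t)=\sum_{n=0}^\infty\E\left[g(t/\Gamma_n)\right].$$
Since $\gamma\le1/e$, at most one of the numbers $g(t/\Gamma_n)$ is nonzero, so $0\le u\le1/h$. Also $u(t)=g(t)+\E[u(t/\gamma)]$.

Blackwell's renewal theorem~\cite[Ch.~XI]{Fel} states that for a random walk whose i.i.d.\ steps are positive and nonarithmetic with mean $M$, the expected number of visits to $[v,v+\ell]$ tends to $\ell/M$ as $v\to\infty$. Applying it to $\log(1/\Gamma_n)$, whose steps have mean at least $1$, we get $\lim_{t\to0}u(t)<a/2$. Choose $c'\in(0,1]$ with $u\le a/2$ on $(0,c']$, and set
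$$c=\gamma_0c',\qquad \e=\frac{a\sigma}2=\frac aD,\qquad W=\sigma\left(\frac a2-u\right)\mathbf 1_{(c,\infty)}.$$
If $t>c$ then $\E[W(t/\gamma)]=W(t)+\sigma g(t)$, which gives~\eqref{eq:W}. If $t\le c$ then the left hand side of~\eqref{eq:W} is zero, while $t/\gamma\le c'$ and therefore $W(t/\gamma)\ge0$. The numbers $h,c,\gamma_0,\gamma_1$ depend only on $a$. Hence $b=O_a(1/D)$, and Proposition~\ref{prop:W} applies once $D$ is large in terms of $a$.
\end{proof}

We turn to Proposition~\ref{prop:W}. Until the last step of its proof, $X$ is finite and $\mu(x)=\mu(\{x\})>0$ for all $x\in X$. For $x\in X$ let $\lambda_x$ be the finitely supported measure on $(0,\infty)$ given by
$$\lambda_x((s,t])=\log\frac{\mu(B(x,t))}{\mu(B(x,s))}\qquad(0\le s<t).$$
For $r>0$ define a weight $w_r$ and a measure $\omega_r$ on $X$ by
$$w_r(x)=\exp\left(\int W(t/r)\,d\lambda_x(t)\right),\qquad\omega_r(x)=w_r(x)\mu(x).$$
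Since $W\le\e$ and $W$ vanishes on $(0,c]$,
\begin{equation}\label{eq:wbound}
w_r(x)\le\mu(B(x,cr))^{-\e},\qquad\text{and}\qquad w_r\equiv1\ \text{ if }\ cr\ge\diam(X).
\end{equation}
Integrate~\eqref{eq:W}, evaluated at $t/r$, against $d\lambda_x(t)$. Exponentiating and using Jensen's inequality gives
\begin{equation}\label{eq:jensen}
w_r(x)\le\E\left[w_{\gamma r}(x)\frac{\mu(B(x,\gamma r))}{\mu(B(x,\gamma r+\sigma r))}\right].
\end{equation}

The next lemma is the main step. Its proof starts with the fragmentation of Naor and Tao~\cite{NT}, which descends from~\cite{CKR,MN07}, and then passes to a minimal subset with a small neighborhood. A similar choice appears in Petridis's proof of Pl\"unnecke's inequality~\cite{Pet}. Moving discarded mass to the part that is kept is also the idea behind the core--envelope flow of~\cite{Men26}; the point here is that each move is short.

\begin{lemma}\label{lem:step}
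For every nonempty $Z\subseteq X$ and $r>0$ there are nonempty sets $P_1,\ldots,P_n\subseteq Z$, numbers $r_1,\ldots,r_n\in[\gamma_0r,\gamma_1r]$, and a Markov kernel $\Pi$ from $Z$ to $\bigcup_iP_i$ such that
\begin{enumerate}
\item $\diam(P_i)\le2r_i$, and $d(P_i,P_j)>\sigma r$ for $i\ne j$.
\item $\Pi(x,y)=0$ whenever $d(x,y)>\sigma r$.
\item $\sum_{x\in Z}\omega_r(x)\Pi(x,y)\le\omega_{r_i}(y)$ for all $i$ and all $y\in P_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $s=\sigma r$. Let $z_1,z_2,\ldots$ be independent samples from $\mu$, independent of $\gamma$, and define
$$U_j=\{x\in Z:\ d(x,z_j)\le\gamma r\ \text{ and }\ d(x,z_l)>\gamma r+s\text{ for all }l<j\},\qquad U=\bigcup_{j}U_j.$$
The sets $U_j$ have diameter at most $2\gamma r$ and mutual distances greater than $s$. A point $x\in Z$ lies in $U$ exactly when the first sample to fall in $B(x,\gamma r+s)$ falls in $B(x,\gamma r)$. Given $\gamma$, the probability of this is the ratio in~\eqref{eq:jensen}. Hence $\E[\omega_{\gamma r}(U)]\ge\omega_r(Z)$. Fix an outcome for which $\omega_{r'}(U)\ge\omega_r(Z)$, where $r'=\gamma r$.

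For nonempty $V\subseteq Z$ write $\mathcal N(V)=Z\cap V^{+s}$. The set $V=U$ is nonempty and satisfies
\begin{equation}\label{eq:minimal}
\omega_r(\mathcal N(V))\le\omega_{r'}(V).
\end{equation}
Let $V$ be minimal under inclusion among the nonempty subsets of $U$ that satisfy~\eqref{eq:minimal}. We claim that
\begin{equation}\label{eq:hall}
\omega_r(T)\le\omega_{r'}(V\cap T^{+s})\qquad\text{for every nonempty }T\subseteq\mathcal N(V).
\end{equation}
Indeed, $Q=V\cap T^{+s}$ is nonempty. If $Q=V$, use~\eqref{eq:minimal}. Otherwise $V\setminus Q$ violates~\eqref{eq:minimal}, and $T$ is disjoint from $\mathcal N(V\setminus Q)$. Thus
$$\omega_r(T)\le\omega_r(\mathcal N(V))-\omega_r(\mathcal N(V\setminus Q))\le\omega_{r'}(V)-\omega_{r'}(V\setminus Q)=\omega_{r'}(Q).$$

By the weighted form of Hall's theorem (that is, the max-flow min-cut theorem), \eqref{eq:hall} yields a Markov kernel from $\mathcal N(V)$ to $V$ that moves points by at most $s$ and sends the restriction of $\omega_r$ to a measure dominated by $\omega_{r'}$. Use this kernel for $\Pi$ on $\mathcal N(V)$, and include the nonempty sets $V\cap U_j$ among the $P_i$, each with $r_i=r'$. Every point of $Z\setminus\mathcal N(V)$ is at distance greater than $s$ from $V$. If this set is nonempty, apply the lemma to it, by induction on $|Z|$.
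\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:W}]
Write $\eta=b/(1-2b)$, so that $\eta=b(1+2\eta)$. Assume first that $X$ is finite and $\mu$ has full support. We build a rooted tree whose vertices are pairs $(Z,r)$ with $\diam(Z)\le2r$; call $r$ the label of the vertex. The root is $(X,r_0)$, where $r_0=1+(1+1/c)\diam(X)$. The children of $(Z,r)$ are the pairs $(P_i,r_i)$ of Lemma~\ref{lem:step}. Incomparable vertices have disjoint sets.

The labels decay geometrically, so from some depth onward all the sets are singletons and no longer change. Let $S$ be their union. For distinct $x,y\in S$ let $\rho(x,y)=2r$, where $(Z,r)$ is the deepest vertex with $x,y\in Z$. Then $\rho$ is an ultrametric and $\sigma r<d(x,y)\le2r$. So $S$ has ultrametric distortion at most $2/\sigma$.

Let $Y_0$ have law $\mu$. Obtain $Y_{k+1}$ from $Y_k$ by applying the kernel $\Pi$ of the vertex of depth $k$ that contains $Y_k$. This sequence is eventually equal to a random point $Y\in S$, and we let $\nu$ be the law of $Y$. Since $w_{r_0}\equiv1$, part~(3) of Lemma~\ref{lem:step} shows by induction that
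\begin{equation}\label{eq:invariant}
\Pr[Y_k=y]\le w_r(y)\mu(y)\qquad\text{if }(Z,r)\text{ has depth }k\text{ and }y\in Z.
\end{equation}

Fix $\Delta>0$ and a nonempty $A\subseteq X$ with $\diam(A)\le\Delta$. Put $\Lambda=(1+2\eta)\Delta/(c\gamma_0)$, and let $\tau$ be the first $k$ for which the vertex of depth $k$ containing $Y_k$ has label at most $\Lambda$. The vertices at which this can first happen are pairwise incomparable, so they have disjoint sets. Each of them is either the root or has label greater than $\gamma_0\Lambda$. Hence~\eqref{eq:wbound} and~\eqref{eq:invariant} give
$$\Pr[Y_\tau=y]\le\frac{\mu(y)}{\mu(B(y,(1+2\eta)\Delta))^\e}\qquad\text{for all }y\in X.$$
By part~(2) of Lemma~\ref{lem:step},
$$d(Y_\tau,Y)\le\sum_{j=0}^\infty\sigma\gamma_1^j\Lambda=b(1+2\eta)\Delta=\eta\Delta.$$
The set $A^{+\eta\Delta}$ has diameter at most $(1+2\eta)\Delta$, so it lies in $B(y,(1+2\eta)\Delta)$ for each of its points $y$. Consequently
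\begin{equation}\label{eq:finite}
\nu(A)\le\Pr\left[Y_\tau\in A^{+\eta\Delta}\right]\le\sum_{y\in A^{+\eta\Delta}}\frac{\mu(y)}{\mu(A^{+\eta\Delta})^\e}=\mu\left(A^{+\eta\Delta}\right)^{1-\e}.
\end{equation}

For a general compact $X$ we take a limit, much as in~\cite[Sec.~2]{MN-haus}. Let $\mu_n$ be the image of $\mu$ under a Borel map with finite range that moves points by at most $1/n$. Let $(S_n,\nu_n)$ be the pair constructed above in the support of $\mu_n$. Along a subsequence, $S_n$ converges in the Hausdorff metric to a compact set $S$, and $\nu_n$ converges weakly to a probability measure $\nu$ supported on $S$. Condition~\eqref{eq:chain} with $D=2/\sigma$ passes to $S$.

Let $A$ be a nonempty Borel set of diameter $\Delta\ge0$, and let $\delta>0$. The open set $O=\{x:\ d(x,A)<\delta\}$ has diameter at most $\Delta+2\delta$. By~\eqref{eq:finite},
$$\nu(A)\le\nu(O)\le\liminf_{n\to\infty}\nu_n(O)\le\liminf_{n\to\infty}\mu_n\left(O^{+\eta(\Delta+2\delta)}\right)^{1-\e}\le\mu\left(A^{+(\eta\Delta+(2+2\eta)\delta)}\right)^{1-\e}.$$
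Letting $\delta\to0$ proves~\eqref{eq:sets}.
\end{proof}

\begin{remark}\label{rem:circle}
Let $X$ be the circle of length $2$ with its geodesic metric and normalized length measure $\mu$. Suppose that $(S,\nu)$ is a skeleton with distortion $D$, dilation $C$ and any positive exponent. For $z\in X$ the set $S$ lies in the ball of radius $1-d(z,S)$ about the antipode of $z$. The $C$-dilate of this ball must have full $\mu$-measure, so $d(z,S)\le1-1/C$. It follows that $\diam(S)\ge1/C$, and that every arc of $X\setminus S$ has length at most $2(1-1/C)$. By~\eqref{eq:chain} we get $1/C\le2D(1-1/C)$, that is, $C\ge1+1/(2D)$.
\end{remark}

\section{Products of random metrics}

Here we prove Theorem~\ref{thm:lower} and Corollary~\ref{cor:hausdorff}. Random metrics with distances $1$ and $2$ are the known obstruction at distortions below $2$; see~\cite{BFM,BLMN}. Our space is the $\ell_1$ product of $K$ independent such metrics.

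Write $[n]=\{1,\ldots,n\}$. Throughout, $K$ is fixed, $N$ is large, and $o(1)$ denotes a quantity that tends to $0$ as $N\to\infty$ at a rate depending only on $K$. Put
$$X=[N]^K,\qquad m=\lceil(\log N)^2\rceil,\qquad\kappa=(\log N)^{-1/3}.$$
Given symmetric functions $\chi_1,\ldots,\chi_K:[N]^2\to\{-1,1\}$, write $\chi_J(x,y)=\prod_{i\in J}\chi_i(x_i,y_i)$ for $J\subseteq[K]$ and $x,y\in X$.

\begin{lemma}\label{lem:random}
The functions $\chi_i$ can be chosen so that the following holds. Let $i\in J\subseteq[K]$, and let $x^1,\ldots,x^m,y^1,\ldots,y^m\in X$ have $2m$ distinct $i$-th coordinates. Then for all vectors $u_a,v_b$ in the unit ball of a real Hilbert space,
\begin{equation}\label{eq:random}
\bigg|\sum_{a,b=1}^m\chi_J(x^a,y^b)\langle u_a,v_b\rangle\bigg|\le2\kappa m^2.
\end{equation}
\end{lemma}

\begin{proof}
Choose the values independently and uniformly, subject to symmetry. Fix $i$, $J$, the $2m$ points, and signs $u_a,v_b\in\{-1,1\}$. Conditioned on $\{\chi_l\}_{l\ne i}$, the $m^2$ summands are independent uniform signs. By Hoeffding's inequality their sum exceeds $\kappa m^2$ in absolute value with probability at most $2\exp(-\kappa^2m^2/2)$. There are $\exp(O_K(m\log N))$ choices in all, and $\kappa^2m^2\ge m(\log N)^{4/3}$. So with positive probability all these sums are at most $\kappa m^2$ in absolute value. By Grothendieck's inequality (see~\cite{Pis}), replacing signs by vectors in a Hilbert unit ball increases the maximum of a real bilinear form by a factor less than $2$.
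\end{proof}

Fix such functions and define
$$d(x,y)=\sum_{i:\ x_i\ne y_i}\frac{3+\chi_i(x_i,y_i)}2.$$
Each coordinate contributes a metric with nonzero values in $\{1,2\}$, so $d$ is a metric. For $I\subseteq[K]$ consider the nonnegative functions
\begin{equation}\label{eq:phi}
\phi_I^\pm(x,y)=\prod_{i\in I}\big(1\pm\chi_i(x_i,y_i)\big)=1+\sum_{\emptyset\ne J\subseteq I}(\pm1)^{|J|}\chi_J(x,y).
\end{equation}
If $x$ and $y$ differ exactly in the coordinates $I$, then $\phi_I^+(x,y)\ne0$ implies $d(x,y)=2|I|$, and $\phi_I^-(x,y)\ne0$ implies $d(x,y)=|I|$.

\subsection{Ultrametric subsets}
An \emph{$I$-face} is a subset of $X$ obtained by fixing all the coordinates outside $I$. Its dimension is $|I|$. Let $\pi_J$ be the projection onto the coordinates $J$. The next lemma follows the usual sunflower argument of Erd\H{o}s and Rado.

\begin{lemma}\label{lem:faces}
Let $T$ be a subset of an $I$-face, and let $k=|I|$.
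\begin{enumerate}
\item If $k\ge1$ and at least one of the distances $k,2k$ does not occur in $T$, then $T$ is covered by at most $2mK$ subfaces of dimension $k-1$.
\item If all nonzero distances in $T$ exceed $k$, then $|T|\le(2mK)^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take a maximal family of points of $T$ any two of which differ in all the coordinates of $I$. If it had $2m$ members $x^a,y^b$, then~\eqref{eq:random} and~\eqref{eq:phi} would give $\sum_{a,b}\phi_I^\pm(x^a,y^b)\ge m^2(1-2^{K+1}\kappa)>0$ for both signs. Both distances would then occur. So the family has fewer than $2m$ members, and each point of $T$ agrees with one of them in a coordinate of $I$. This proves (1), and (2) follows from (1) by induction on $k$.
\end{proof}

\begin{proof}[Proof of part (1) of Theorem~\ref{thm:lower}]
The argument is a multiscale form of the Singleton bound for codes. Put $u_0=0$ and $u_k=k+1-\lceil2k/D\rceil$ for $k\ge1$. Since $D\ge2$, the sequence $u_k$ is nondecreasing and $0\le u_k\le k$. Let $L=2^K(2mK)^{K+1}$. We prove by induction on $k=|I|$ that if $T\subseteq S$ lies in an $I$-face, then
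\begin{equation}\label{eq:singleton}
|T|\le L^k\max\{|\pi_J(T)|:\ J\subseteq I,\ |J|=u_k\}.
\end{equation}
For $T=S$ this gives $|S|\le L^KN^{u_K}$, as required.

The case $k=0$ is trivial. For $k\ge1$ let $t=k-u_k<2k/D$. Join two points of $T$ if their distance is at most $t$, and let $C$ range over the connected components of this graph. By~\eqref{eq:chain} we have $\diam(C)\le Dt<2k$. So $C$ is covered by at most $2mK$ subfaces of dimension $k-1$. Apply the inductive hypothesis in each of them. Since $u_{k-1}\le u_k$, and enlarging $J$ can only increase $|\pi_J(C)|$, we get
\begin{equation}\label{eq:component}
|C|\le2mKL^{k-1}\sum_{J\subseteq I,\ |J|=u_k}|\pi_J(C)|.
\end{equation}
For each such $J$, the fibers of $\pi_J$ in the $I$-face are faces of dimension $t$. Points of different components are more than $t$ apart, so by part~(2) of Lemma~\ref{lem:faces} a fiber meets at most $(2mK)^K$ components. Thus $\sum_C|\pi_J(C)|\le(2mK)^K|\pi_J(T)|$. Summing~\eqref{eq:component} over $C$ proves~\eqref{eq:singleton}.
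\end{proof}

\subsection{Hilbertian subsets}
Let $D=2+4^{-K}K^{-2}$, and let $f$ map a nonempty set $S\subseteq X$ into Hilbert space with
$$d(x,y)\le\|f(x)-f(y)\|\le Dd(x,y)\qquad(x,y\in S).$$
After a translation we may assume that $\|f\|\le6K$ on $S$.

We first pass to a regular subset of $S$, in the spirit of F\"uredi's lemma on intersection structures~\cite{Fur}. For nonempty $T\subseteq S$, $I\subseteq[K]$ and $i\in[K]$, let $q_T(I,i)=\Pr[x_i=y_i]$, where $x$ is uniform in $T$ and $y$ is uniform among the points of $T$ that agree with $x$ on $I$. Thus $q_T(I,i)=1$ means that on $T$ the coordinates in $I$ determine the $i$-th coordinate.

Start with $T=S$. If $m^{-3}\le q_T(I,i)<1$ for some pair $(I,i)$, then in each fiber of $\pi_I$ choose a most frequent value of the $i$-th coordinate and keep only the points with that value. A probability vector $p$ satisfies $\max_jp_j\ge\|p\|_2^2$, so this keeps at least $m^{-3}|T|$ points. From then on $q_T(I,i)=1$. After at most $K2^K$ steps we reach a set $T$ such that
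\begin{equation}\label{eq:regular}
|T|\ge m^{-3K2^K}|S|,\qquad\text{and}\qquad q_T(I,i)\in[0,m^{-3})\cup\{1\}\ \text{ for all }I,i.
\end{equation}
It now suffices to prove that $|T|\le N$.

The map $\cl(I)=\{i:\ q_T(I,i)=1\}$ is a closure operator on $[K]$. In particular, intersections of closed sets are closed. Given closed sets $F,F'$, choose $x\in T$ uniformly. Then choose $y,y'\in T$, independently given $x$, uniformly among the points that agree with $x$ on $F$ and on $F'$, respectively. Define
$$\Psi(y,y')=\|f(y)-f(y')\|^2,\qquad\mathcal E(F,F')=\E[\Psi(y,y')].$$
The next lemma says that, on average, $f$ has to treat the pair $y,y'$ both as a far pair and as a near pair.

\begin{lemma}\label{lem:average}
If $F,F'$ are closed and $k=K-|F\cap F'|$, then $4k^2-o(1)\le\mathcal E(F,F')\le D^2k^2+o(1)$.
\end{lemma}

\begin{proof}
The points $y,y'$ agree outside $I=[K]\setminus(F\cap F')$. Fix $i\in I$; by symmetry we may assume that $i\notin F$. Conditioned on $\pi_F(x)$, the point $y$ is independent of $(x,y')$ and has the same law as $x$. Let $p$ and $p'$ be the conditional laws of $y_i$ and $y_i'$ given $\pi_F(x)$. Then $\E\|p\|_2^2=q_T(F,i)<m^{-3}$ by~\eqref{eq:regular}. If $i\in F'$ then $y_i'=x_i$, so $p'=p$. If $i\notin F'$ then $p'$ is the conditional expectation of the law of $y_i'$ given $x$, so convexity gives $\E\|p'\|_2^2\le q_T(F',i)<m^{-3}$. In both cases we also get $\Pr[y_i=y_i']=\E\langle p,p'\rangle\le m^{-3}$.

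Conditioned on $\pi_F(x)$, draw $m$ copies of $y$ and $m$ copies of $y'$, all independently. By the preceding estimates, their $i$-th coordinates are distinct with total probability at least $1-2/m$. Each of the $m^2$ pairs consisting of a copy of $y$ and a copy of $y'$ has the law of $(y,y')$. Moreover,
$$\Psi(y,y')=\|f(y)\|^2+\|f(y')\|^2-2\langle f(y),f(y')\rangle,$$
and each of these three terms is an inner product of a bounded function of $y$ with a bounded function of $y'$. Averaging over the $m^2$ pairs and using~\eqref{eq:random}, we find that for every $J\ni i$,
$$\E[\chi_J(y,y')]=o(1)\qquad\text{and}\qquad\E[\chi_J(y,y')\Psi(y,y')]=o(1).$$

Since $i\in I$ was arbitrary, these estimates hold for all nonempty $J\subseteq I$. By~\eqref{eq:phi},
$$\E[\phi_I^\pm(y,y')]=1+o(1)\qquad\text{and}\qquad\E[\phi_I^\pm(y,y')\Psi(y,y')]=\mathcal E(F,F')+o(1).$$
With probability $1-o(1)$ the points $y,y'$ differ exactly on $I$. On that event $\phi_I^+\Psi\ge4k^2\phi_I^+$ and $\phi_I^-\Psi\le D^2k^2\phi_I^-$. All these functions are bounded in terms of $K$, so taking expectations proves the lemma.
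\end{proof}

\begin{proof}[Proof of part (2) of Theorem~\ref{thm:lower}]
Suppose that $|T|>N$. If $\cl(I)=[K]$ then $\pi_I$ is injective on $T$, so $|I|\ge2$. Take such a set of minimum size and write it as $I_0\cup\{i_0,j_0\}$, with distinct $i_0,j_0\notin I_0$. For $l\in[K]$ put $H_l=\cl(I_0\cup\{l\})$. By minimality $H_l\ne[K]$, so no $H_l$ contains both $i_0$ and $j_0$.

For $P\subseteq[K]$ let $F_P=\bigcap_{l\in P}H_l$, with $F_\emptyset=[K]$. These sets are closed. For $G\subseteq[K]$ define
$$\beta(G)=\sum_{P\subseteq[K]}(-1)^{|P|}\mathbf 1_{\{G\subseteq F_P\}}=\prod_{l=1}^K\left(1-\mathbf 1_{\{G\subseteq H_l\}}\right).$$
Then $\beta(\emptyset)=0$, $\beta(\{i\})=0$ for every $i$, and $\beta(\{i_0,j_0\})=1$. Expanding the square gives
\begin{equation}\label{eq:positive}
\sum_{P,Q\subseteq[K]}(-1)^{|P|+|Q|}\big(K-|F_P\cap F_Q|\big)^2=K^2\beta(\emptyset)^2-2K\sum_{i=1}^K\beta(\{i\})^2+\sum_{i,j=1}^K\beta(\{i,j\})^2\ge2.
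\end{equation}

On the other hand, let $g_F=\E[f(x)\mid\pi_F(x)]$. The points $y,y'$ are uniform in $T$ and independent given $x$, so $\mathcal E(F,F')=2\E\|f(x)\|^2-2\E\langle g_F,g_{F'}\rangle$. Therefore
\begin{equation}\label{eq:negative}
\sum_{P,Q\subseteq[K]}(-1)^{|P|+|Q|}\mathcal E(F_P,F_Q)=-2\E\bigg\|\sum_{P\subseteq[K]}(-1)^{|P|}g_{F_P}\bigg\|^2\le0.
\end{equation}
By Lemma~\ref{lem:average}, each of the $4^K$ terms in~\eqref{eq:negative} differs from four times the corresponding term in~\eqref{eq:positive} by at most $(D^2-4)K^2+o(1)$. Hence
$$8\le4^KK^2(D^2-4)+o(1)\le5+o(1).$$
This is false for large $N$. So $|T|\le N$, and~\eqref{eq:regular} completes the proof.
\end{proof}

\subsection{Hausdorff dimension}
We pass from finite spaces to a compact one by an infinite product, as is done for the examples in~\cite{MN-haus}.

\begin{proof}[Proof of Corollary~\ref{cor:hausdorff}]
Apply Theorem~\ref{thm:lower} with $K=j$ and rescale. This gives a metric space $(X_j,d_j)$ with $n_j\ge(2j)^\alpha$ points and nonzero distances in $[1/(2j),1]$, in which every subset that embeds into Hilbert space with distortion $2$ has at most $n_j^{2/j}$ points. Put $s_0=1$ and $s_j=(n_1\cdots n_j)^{-1/\alpha}$, so that $s_j\le s_{j-1}/(2j)$. On $\Omega=\prod_{j\ge1}X_j$ define $d(x,y)=s_{j-1}d_j(x_j,y_j)$, where $j$ is the first index with $x_j\ne y_j$. Then $(\Omega,d)$ is a compact metric space.

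Fixing the first $j$ coordinates partitions $\Omega$ into $s_j^{-\alpha}$ cylinders of diameter at most $s_j$, so $\dim_H(\Omega)\le\alpha$. If $s_j/(2j+2)\le r<s_{j-1}/(2j)$, then a ball of radius $r$ lies in one such cylinder. Its measure under the product of the uniform measures is therefore at most $((2j+2)r)^\alpha$. Since $r<2^{1-j}$, this equals $r^{\alpha-o(1)}$ as $r\to0$. By the mass distribution principle, $\dim_H(\Omega)=\alpha$.

Suppose that $S\subseteq\Omega$ embeds into Hilbert space with distortion $2$. Within a cylinder of depth $l-1$, choose one point of $S$ from each cylinder of depth $l$ that meets $S$. These points form a rescaled copy of a subset of $X_l$, so there are at most $n_l^{2/l}$ of them. Thus, as $j\to\infty$, the set $S$ is covered by at most $\prod_{l\le j}n_l^{2/l}=s_j^{-o(1)}$ sets of diameter at most $s_j$. Hence $\dim_H(S)=0$.
\end{proof}

\end{document}
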